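# LOCAL INVERSE SCATTERING FOR NONLINEAR HYPERBOLIC SYSTEMS: DIRAC FIELDS AND ANISOTROPIC ELASTICITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that sources and measurements in any connected open set determine a nondegenerate nonlinear hyperbolic system, up to a change of variables, in the whole causal diamond of that set. The manifold, the principal part, the lower order terms and the nonlinearity are all unknown. The system may be quasilinear and may have several wave speeds. We assume that its characteristic variety is irreducible and that the fastest sheet is smooth and strongly convex. For semilinear Dirac equations on globally hyperbolic spacetimes, the only condition left is that no component of the nonlinearity is a polynomial of degree at most two. For generic anisotropic hyperelastic media whose fastest wave is separated from the others, we determine the density and the stored energy, including all 21 stiffnesses, with no gauge. The proof continues wave collisions to complex covectors and applies a Liouville theorem there.

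## 1. Introduction

The nonlinear Dirac equation $i\partial_tu+i\alpha\cdot\nabla u-\beta u=F(x,u)$ describes self-interacting fermions. Yi [Yi] proved that the map sending all small data at time $0$ to the solution at time $T$ determines $\partial_z^3F$ near $z=0$, whatever the form of $F$. In that result the principal part is known and the data are given on all of space. Behind it lies a question that goes back to Kurylev, Lassas and Uhlmann [KLU]: can an observer confined to a small region determine a nonlinear hyperbolic *system* whose form is not known in advance? The question is equally natural in elasticity, where the wave cones are not Lorentzian.

We study equations
$$N(u)=f\quad\text{on }M,\tag{1.1}$$
with the following notation.

1. $M$ is a manifold of dimension $1+n\ge3$, and $U\subset M$ is open and connected.
2. $N$ is a smooth nonlinear differential operator of order $m\geq 1$ between real vector bundles $E,E'$ of equal rank. Complex bundles are regarded as real.
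3. The source $f$ ranges over a convex open neighborhood $\mathcal B$ of $0$ in $C_c^\infty(U;E')$. The solution $u_f$ is smooth, depends smoothly on $f$, and satisfies $u_0=0$. Smoothness, limits and neighborhoods in $f$ always refer to finite dimensional affine families.
4. $L=N'(u_f)$ is the linearization, $L^*$ is its formal transpose, and the principal symbol $p$ is defined by $L(e^{\tau\phi}a)=e^{\tau\phi}(\tau^mp(x,d\phi)a+O(\tau^{m-1}))$.

We make three hyperbolicity assumptions. The first is a polynomial form of the factorization in [De].

**(H1)** There are real homogeneous polynomials $\tilde p$ and $q$ in $\xi$, of degrees $D-m$ and $D$ and smooth in $(f,x)$, such that $\tilde p\,p=q\,\mathrm{Id}$. The scalar polynomial $q(x,\cdot)$ is irreducible over $\mathbb C$.

**(H2)** Some component $\Gamma_x$ of $\{q\ne0\}\subset T_x^*M$, varying continuously with $(f,x)$, is the cone over a bounded convex domain with positively curved boundary, and $\partial_\xi q\ne0$ on $\partial\Gamma_x\setminus0$. The dual cones $C_x\subset T_xM$ lie in the future cones of one globally hyperbolic Lorentzian metric $\hat g$.

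We write $J^\pm$ and $I^\pm$ for the causal and chronological futures and pasts defined by the cones $C_x$.

**(H3)** $L$ and $L^*$ have continuous right inverses $Q,Q^*:C_c^\infty\to C^\infty$ with $\operatorname{supp}Qh\subset J^+(\operatorname{supp}h)$ and $\operatorname{supp}Q^*h\subset J^-(\operatorname{supp}h)$. The difference $u_{f+h}-u_f$ is supported in the $\hat g$-future of $\operatorname{supp}h$.

Thus $\partial\Gamma$ is the fastest characteristic sheet. The slower sheets may cross. The data and the causal diamond are
$$S(f)=u_f|_U,\qquad \mathbb D_f=I^+(U)\cap I^-(U).$$

We also need waves to interact. Let $N^{(l)}$ be the $l$-th derivative of $N$ at $u_f$. Fix integers $d_l$ such that this multilinear operator contains at most $d_l$ derivatives in total, and let $\mathsf N_l(\xi_1,\dots,\xi_l)$ be its symbol of degree $d_l$. Put $e_1=0$ and
$$e_k+m=\max\,(d_l+e_{|J_1|}+\dots+e_{|J_l|}),$$
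where the maximum is over partitions of $k$ indices into $l\ge2$ blocks $J_1,\dots,J_l$.

**Definition 1.1.** Let $\Pi\subset T_x^*M$ be a three dimensional real subspace, and let $X=\{\xi\in\Pi\otimes\mathbb C:\xi\neq0,\ q(\xi)=0\}$. A *$k$-collision at $\zeta\in X$*, $k\ge3$, is a tuple $(\xi_1,\dots,\xi_k)\in X^k$ such that $\xi_1,\xi_2,\xi_3$ are linearly independent and, with $\xi_J=\sum_{j\in J}\xi_j$,
$$\zeta+\xi_1+\dots+\xi_k=0,\qquad q(\xi_J)\ne0\quad(2\le|J|\le k-1).$$
For polarizations $a_j\in\ker p(\xi_j)$, its *amplitude* $\mathcal A=\mathcal A_{\{1,\dots,k\}}$ is defined recursively by
$$\mathcal A_J={\sum}'\,\mathsf N_l(\xi_{J_1},\dots,\xi_{J_l})(a_{J_1},\dots,a_{J_l}),\qquad a_J=-p(\xi_J)^{-1}\mathcal A_J.\tag{1.2}$$
The sum is over the partitions of $J$ that attain the maximum above.

**Definition 1.2.** The subspace $\Pi$ is *good* if

- (a) $d(q|_\Pi)\neq0$ on $X$;
- (b) for every $\zeta\in X$, the amplitudes of collisions at $\zeta$ and the range of $p(\zeta)$ together span $E'_x\otimes\mathbb C$;
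- (c) at some $\zeta\in X$, some $3$-collision has amplitude outside the range of $p(\zeta)$.

The pair $(f,x)$ is *regular* if good subspaces are dense among the three dimensional subspaces of $T_x^*M$.

**(H4)** Every pair $(f,x)$ with $x\in\mathbb D_f$ is a limit of regular pairs.

Two systems, possibly on different manifolds, *have the same data* if they share $U$, $\mathcal B$, and the bundles and cones over $U$, and if $S_1=S_2$. Our main result is the following.

**Theorem 1.1.** *Suppose that two systems satisfy (H1)–(H4) and have the same data.*

*(i) There are diffeomorphisms $\Phi_f:\mathbb D_f^{(1)}\to\mathbb D_f^{(2)}$, covered by bundle isomorphisms $A_f:E_1\to E_2$ and $B_f:E_1'\to E_2'$, such that*
$$N_2'(u^{(2)}_f)\,A_f=B_f\,N_1'(u_f^{(1)}).$$
*These maps are smooth in $f$ and equal the identity over $U$.*

*(ii) If $\operatorname{rank}E\ge2$, the systems differ by a change of independent and dependent variables. More precisely, for every $f_0\in\mathcal B$ and $x_0\in\mathbb D^{(1)}_{f_0}$ there is a local diffeomorphism $\Psi$ from the total space of $E_1$ to that of $E_2$ such that $\Psi(u_f^{(1)}(x))=u_f^{(2)}(\Phi_f(x))$ for $(f,x)$ near $(f_0,x_0)$.*

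*(iii) If $N_i(u)=P_iu-F_i(x,u)$ with $P_i$ linear, then $\Phi,A,B$ do not depend on $f$. Moreover $N_2(Au)=BN_1(u)$ for every section $u$ over $\mathbb D^{(1)}$ with values in the attained set $\{u_f^{(1)}(x)\}$. This set is an open neighborhood of the zero section.*

We give two applications. A first order operator $P$ on a Lorentzian manifold is of *Dirac type* if $\tilde p\,p=g^{-1}(\xi,\xi)\mathrm{Id}$ for some smooth $\tilde p$ linear in $\xi$. Its zeroth order term is arbitrary. Let $F:E\to E'$ be smooth and fiber preserving, with $F(x,0)=0$, and assume:

**(N)** There is no nonempty open subset of $E$ on which a component $\langle\ell(x),F(x,z)\rangle$, with $\ell$ smooth and nowhere zero, is a polynomial of degree at most two in $z$.

For example, $\langle\beta z,z\rangle z$ and the Soler nonlinearity $\langle\beta z,z\rangle\beta z$ satisfy (N).

**Theorem 1.2.** *Let $P_i$ be of Dirac type on globally hyperbolic spacetimes $(M_i,g_i)$ of dimension at least three, and let $F_i$ satisfy (N). Let $U$ be a common connected, relatively compact open set on which the metrics, time orientations and bundles agree. Suppose that the retarded solutions of $P_iu-F_i(x,u)=f$ agree on $U$ for all small $f\in C_c^\infty(U)$. Then the conclusion of Theorem 1.1(iii) holds, and $\Phi$ is conformal.*

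Next consider nonlinear elasticity on $(0,T)\times\mathbb R^3$:
$$\rho(x)\partial_t^2u-\operatorname{div}\partial_GW(x,\nabla u)=f,\qquad W(x,G)=\mathcal W(x,\mathcal E),\quad \mathcal E=\tfrac12(G+G^t+G^tG).\tag{1.3}$$
A *medium* is a smooth pair $(\rho,\mathcal W)$ with $\rho>0$ and $\mathcal W=O(|\mathcal E|^2)$. We assume:

**(E)** The density and the stiffness tensor $\partial_{\mathcal E}^2\mathcal W(x,0)$ are bounded and uniformly positive. At each $x$, the largest eigenvalue of the Christoffel matrix is simple in every direction, and the sextic $\det p$ is irreducible.

This is an open condition. Its pointwise part holds for generic tensors near an isotropic one.

**Theorem 1.3.** *There is a residual set of media, in the Whitney $C^\infty$ topology, with the following property. Let two media in this set satisfy (E), and let $O\subset\mathbb R^3$ be bounded, open and connected. Suppose that the solutions of (1.3) with zero initial data agree on $U=(0,T)\times O$ for all small $f\in C_c^\infty(U)$. Then*
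$$\rho_1(x)=\rho_2(x),\qquad \mathcal W_1(x,\cdot)=\mathcal W_2(x,\cdot)\ \text{ near }\mathcal E=0,$$
*at every $x$ whose fastest travel time to $O$ in the first medium is less than $T/2$.*

**Remarks.**

1. By finite speed of propagation, the diamond is the largest region that can be determined. The transformations in Theorem 1.2 preserve the data, so they cannot be removed.
2. We assume no analyticity, and we allow conjugate points and caustics. In Theorems 1.1 and 1.2, all coefficients may depend on time.
3. Yi's theorem needs no condition such as (N), so it is not a special case of ours. We do not treat gauge theories, reducible characteristic varieties such as that of isotropic elasticity, or conical points on the fastest sheet.

We now describe earlier work and the method. Higher order linearization and the use of earliest arrivals come from [KLU]. Scalar equations with more general nonlinearities are treated in [LUW, FLO, CLZ], and operators of real principal type with boundary data in [OSSU]. For systems, the local data results we know concern particular equations with Lorentzian cones. They include cubic connection wave equations on a known spacetime [CLOP1, OZ], the Standard Model on Minkowski space [CLOP2], the Einstein–scalar equations [KLOU], and compressible fluids [UYZ]. Nonlinear isotropic elasticity is treated in [HUW, UZ], and linear anisotropic elasticity with piecewise constant coefficients in [CNO]. We know of no earlier uniqueness theorem for generic smooth anisotropic media.

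We use three-wave collisions and compare transports as in [CLOP1], use Gaussian beams as in [FO, FLO], and linearize at nonzero solutions as in [SUW, Yi]. Broken geodesics were used to determine geometry in [KLU2, HILS]. The idea that irreducibility lets one sheet determine the others is from [HILV]. Three difficulties remain.

- **Unknown transport and unknown nonlinearity.** A collision measures only a combination of the two. Yi avoids this by moving the collision to the initial surface, which is impossible with local data.
- **Terms that transport does not see.** The Dirac mass is one example. In general, the leading transport equation sees only the action of the subprincipal part on fast polarizations.
- **Several speeds.** Two fast waves can create a slow one, whose propagation we cannot describe.

For the third difficulty, we show that knowing when two fast rays meet is enough to determine the geometry. For the first two, we fix the incoming waves and vary the outgoing covector. The full expansion of the collision then depends rationally on that covector, apart from the unknown outgoing amplitude. Condition (b) forces the comparison between the two systems to extend without poles to a complex curve. A Liouville theorem shows that this comparison is multiplication by a matrix. The argument was suggested by the Coleman–Mandula theorem [CM], which restricts the symmetries of a nontrivial analytic scattering matrix.

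The paper is organized as follows. Section 2 derives the interaction integrals, and Section 3 collects facts about rays, the characteristic variety and beams. Section 4 computes collisions. Section 5 constructs $\Phi_f$, and Section 6 determines the linearized operator. Section 7 proves Theorem 1.1, and Section 8 proves Theorems 1.2 and 1.3.

## 2. Asymptotic analysis

Fix $f$, which we usually omit from the notation. Call a section *retarded* if it is supported in the $\hat g$-future of a compact set. For retarded $w$ and $\psi\in C_c^\infty$, integration by parts gives
$$\int\langle\psi,w\rangle=\int\langle Q^*\psi,Lw\rangle.\tag{2.1}$$
Hence $w$ is determined by $Lw$. Near a point $x$ it equals $Q(\chi Lw)$, if the cutoff $\chi$ is $1$ near $J^-(x)\cap\operatorname{supp}Lw$.

A family of sections depending on $\lambda\to\infty$ is *tempered* if each $C^\infty$ seminorm grows at most polynomially. It is *negligible* if each seminorm is $O(\lambda^{-\infty})$. Our retarded families will be supported in the future of a fixed compact set. By continuity of $Q$, if $Lw$ is tempered or negligible on a set $I^-(K)$, then so is $w$.

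Let $h_0,h_1,\dots,h_k$ be smooth and compactly supported in $U$. For $J\subset\{1,\dots,k\}$, let $w_J$ be the mixed derivative of $u_{f+\sum\epsilon_jh_j}$ in the variables $\epsilon_j$, $j\in J$, at $\epsilon=0$. These sections are retarded, and
$$w_j=Qh_j,\qquad Lw_J=-\sum N^{(l)}(w_{J_1},\dots,w_{J_l}),\tag{2.2}$$
where the sum is over partitions of $J$ into $l\ge2$ blocks. Put $v=Q^*h_0$ and
$$\mathcal I=\int\Big\langle v,\sum N^{(l)}(w_{J_1},\dots,w_{J_l})\Big\rangle,\tag{2.3}$$
summing over such partitions of $\{1,\dots,k\}$. We allow complex sources by multilinearity.

**Proposition 2.1.** *Two systems with the same data have the same integrals $\mathcal I$, and $L_1=L_2$ over $U$.*

*Proof.* By (2.1), $\mathcal I=-\int\langle h_0,w_{\{1,\dots,k\}}\rangle$, which is a derivative of the data. If $w\in C_c^\infty(U)$, then $w=Q_1L_1w=Q_2L_1w$ on $U$. Now apply $L_2$. ∎

## 3. Microlocal analysis

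This section uses only (H1)–(H3). Everything in it also applies to $L^*$, with time reversed. We write $p^*$ for the principal symbol of $L^*$ and put $\tilde p^*=(-1)^m\tilde p^{\,t}$, so that $\tilde p^*p^*=q\,\mathrm{Id}$. From now on $\partial\Gamma$ excludes $0$.

### 3.1. Notations and rays

A *ray* is the projection of a bicharacteristic of $q$ in $\partial\Gamma$, oriented to the future. By (H2), a covector $\xi\in\partial\Gamma_x$ vanishes on exactly one direction of $C_x$, namely that of its ray. Different covector directions give different ray directions.

The cones $C_x$ are the causal cones of a globally hyperbolic Finsler spacetime, whose lightlike pregeodesics are the rays [JS]. Call a nontrivial ray segment *direct* if it is the only causal curve between its endpoints and these are not conjugate. We use the following standard facts. See [BEE, Chapter 9] for Lorentzian cones and [Mi1, Mi2, AJ] for the Finsler case.

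- **(C1)** The causal relation $\le$ is a closed partial order, and the chronological relation $\ll$ is open. A chain of the two that contains $\ll$ is chronological. We have $\partial J^\pm(x)=J^\pm(x)\setminus I^\pm(x)$, and $J^+(K)\cap J^-(K')$ is compact for compact $K,K'$.
- **(C2)** A causal curve from $x$ to a point outside $I^+(x)$ is a ray segment, and its proper subsegments are direct.
- **(C3)** Short ray segments are direct. Directness is stable under small changes of the segment and of $f$.

To see the stability, suppose it fails. Then nearby endpoints are joined by a second causal geodesic. These geodesics converge to the given segment, which contradicts local injectivity of the exponential map.

For a ray direction $\nu$ based in $U$, let $\gamma^\pm(\nu)$ be the future and past half rays. Let $\mathrm{In}(x)$ consist of those $\nu$ for which $\gamma^+(\nu)$ reaches $x$ by a direct segment. Define $\mathrm{Out}(x)$ in the same way with $\gamma^-(\nu)$. We call these segments, and their covectors at $x$, *incoming* and *outgoing*.

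If $x\in\mathbb D$, then $U$ meets both $I^+(x)$ and $I^-(x)$. Being connected, it meets $\partial J^\pm(x)$. By (C2) and (C3), the incoming and the outgoing covectors therefore form nonempty open subsets of $\partial\Gamma_x$. The base points of $\mathrm{In}(x)$ and $\mathrm{Out}(x)$ are dense in $\partial J^-(x)\cap U$ and $\partial J^+(x)\cap U$, respectively.

**Lemma 3.1.** *Consider direct segments leaving $x$ in different directions. A causal curve meets at most one of them away from $x$. The same holds for segments arriving at $x$.*

*Proof.* Suppose the curve meets two of them, at $r_1\le r_2$. Following the first to $r_1$ and then the curve to $r_2$ gives a second causal curve from $x$ to $r_2$. ∎

### 3.2. The characteristic variety

At a real or complex zero of $q$ where $dq\ne0$, we have $\ker p=\operatorname{range}\tilde p$. Indeed, if $pa=0$, differentiating $\tilde pp=q$ gives $\tilde p(\partial p)a=(\partial q)a$.

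If $\Pi$ satisfies (a), then $X$ is the cone over a smooth plane curve, so it is irreducible. We often use that a nonempty open set of smooth real points of an irreducible variety is Zariski dense.

**Lemma 3.2.** *If a polynomial matrix $r(\xi)$ vanishes on $\ker p(\xi)$ for $\xi$ in a nonempty open subset of $\partial\Gamma_x$, then $r=r'p$ with $r'$ polynomial. In particular, $r=0$ if $\deg r<m$, and these kernels span $E_x$. The same holds within a subspace $\Pi$ satisfying (a).*

*Proof.* By irreducibility, $r\tilde p=qr'$ with $r'$ polynomial. Multiply by $p$ and cancel $q$. ∎

If $r$ is smooth in $(f,x)$, then so is $r'$, because $r'=rp^{-1}$ on $\Gamma$. The next lemma is our Liouville theorem.

**Lemma 3.3.** *Let $\Pi$ satisfy (a). Let $h$ be a holomorphic matrix function on $X$, homogeneous of degree $D-m-r$, with $hp^*=0$. If $r=0$, then $h=H\tilde p^*$ for a constant matrix $H$. If $r>0$, then $h=0$.*

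*Proof.* A homogeneous holomorphic function on the cone over a smooth plane curve is the restriction of a homogeneous polynomial, because $H^1(\mathbb P^2,\mathcal O(j))=0$ for all $j$ [Ha, III.5]. Extend $h$ in this way. Then $hp^*=qH$ on $\Pi$, where $H$ is a homogeneous polynomial of degree $-r$. Multiplication by $\tilde p^*$ gives $h=H\tilde p^*$. ∎

For $\theta\in X^k$ with $\theta_1,\theta_2,\theta_3$ independent, define affine functions $\kappa_j(\xi)$ on $\Pi\otimes\mathbb C$ by
$$\xi+\sum_{j=1}^k\kappa_j(\xi)\theta_j=0,\qquad\kappa_j=1\quad(j\ge4).\tag{3.1}$$

**Lemma 3.4.** *Let $\Pi$ satisfy (a), and let $\zeta\in X$ and $k\ge3$. For $\theta$ outside a proper algebraic subset of $X^k$, the tuple $(\kappa_j(\zeta)\theta_j)$ is a collision at $\zeta$.*

*Proof.* Since $X^k$ is irreducible, it suffices to show that no defining inequality fails identically.

Let $k=3$. The curve has degree $D\ge2$ and contains no line. So we can choose $\xi_3\in X$ such that $\eta=-\zeta-\xi_3$ has $q(\eta)\ne0$. A generic line through $[\eta]$ misses $[\xi_3]$ and meets the curve in at least two points. This gives $\eta=\xi_1+\xi_2$ with $\xi_1,\xi_2,\xi_3\in X$ independent. The inequalities for the other two pairs follow by symmetry.

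For $k>3$, fix directions such that every triple yields a $3$-collision. Consider the affine space of all $\kappa\in\mathbb C^k$ with $\zeta+\sum\kappa_j\theta_j=0$. Solutions supported on a triple show that no $\kappa_j$ vanishes identically there. A triple with two indices in $J$ and one outside shows the same for $q(\xi_J)$. Hence a collision exists. ∎

### 3.3. Gaussian beams and first order linearization

Put $\tau=i\lambda$ and $\hbar=1/\tau$. A *beam* for $L$ along a ray segment $\gamma$ is an expression $e^{\tau\phi}b$, $b\sim\sum_{r\ge0}\hbar^rb_r$, with the following properties.

- On $\gamma$ we have $\phi=0$, and $\pm d\phi$ is a bicharacteristic over $\gamma$.
- $\operatorname{Im}\phi$ is comparable to the squared distance from the ray.
- $q(\cdot,d\phi)$ and all coefficients of $e^{-\tau\phi}L(e^{\tau\phi}b)$ vanish to infinite order on $\gamma$.

Identities between beams refer to Taylor series along $\gamma$.

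Let $\tilde P$ be a differential operator with principal symbol $\tilde p$. Both $\tilde PL$ and $L\tilde P$ have the scalar principal symbol $q$, so the classical construction [Ra] applies to them. Their amplitudes solve transport equations in which $\mathcal Tb_r$ is a linear differential expression in $b_0,\dots,b_{r-1}$. In coordinates,
$$\mathcal T=\partial_\xi q\cdot\partial+\tfrac12\operatorname{tr}(\partial_\xi^2q\,\phi'')+q_{\rm sub}(\cdot,d\phi),\tag{3.2}$$
where $q_{\rm sub}$ is the matrix part of degree $D-1$ of the full symbol. Taylor series of the phase and amplitudes can be prescribed on a transversal hypersurface, subject to the conditions on $\phi$. We record three consequences.

**Extension.** A beam for $L$ given near one point extends uniquely along the ray. Indeed, extend it as a beam for $\tilde PL$. Its image under $L$ solves the transport equations of $L\tilde P$ and vanishes near one point, so it vanishes along the whole ray.

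**Prescribed data.** Take coordinates $y=(y^0,y')$ centered at $x$, with $dy^0\in\Gamma_x$. Let $\xi\in\pm\partial\Gamma_x$ and $\mu>0$. Construct the beam for $L\tilde P$ with $d\phi(x)=\xi$ whose phase and amplitude on $y^0=0$ are
$$\xi\cdot y+i\mu|y'|^2\qquad\text{and}\qquad\varrho(y)c.\tag{3.3}$$
Here $c$ is a constant vector and $\varrho$ is a homogeneous polynomial that is constant in the direction $\dot\gamma(x)$. Applying $\hbar^{D-m}\tilde P$ gives a beam $e^{\tau\phi}b$ for $L$.

We have $\phi''(x)=\mathsf H^0+i\mu\mathsf Q$, where $\mathsf H^0$ and $\mathsf Q$ do not depend on $\mu$, and $\mathsf Q\ge0$ has kernel $\mathbb R\dot\gamma(x)$. When $\varrho=1$, solving successively for $y^0$-derivatives shows that the Taylor coefficients of $\phi$ and $b_r$ at $x$ are polynomials in $\xi$ and $1/dy^0(\partial_\xi q(\xi))$.

Give each $y^j$ *weight* one and $\hbar$ weight two. Then the Taylor series of $b$ at $x$ satisfies
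$$b=\varrho\,\tilde p(\xi)c+\text{terms of higher weight}.\tag{3.4}$$
To prove this, note that the only term of $\hbar^{D-1}e^{-\tau\phi}L\tilde Pe^{\tau\phi}$ that lowers weight is the constant vector field $\partial_\xi q(x,\xi)\cdot\partial$. Subtract $\varrho c$ from the amplitude for $L\tilde P$. If the lowest weight part of the difference had weight at most $\deg\varrho$, it would be killed by this field and vanish on $y^0=0$, so it would be zero. Finally, $\hbar^{D-m}e^{-\tau\phi}\tilde Pe^{\tau\phi}$ equals $\tilde p(\xi)$ plus terms that raise weight.

**Sources.** Take a beam along $\gamma^+(\nu)$. Cut it off just after the base point of $\nu$, and again after the ray has left the past of a given compact set $K$. Apply $L$, and let $h\in C_c^\infty(U)$ be the part of the result near the first cutoff. On $I^-(K)$, the wave $Qh$ equals the cut off beam up to a negligible error. In particular, it is negligible away from $\gamma^+(\nu)$.

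For two systems with the same data, $L_1=L_2$ over $U$. By the extension property, the same $h$ generates a beam in each system. We call these beams *matched*.

**Lemma 3.5.** *Let $x\in\mathbb D$. The $(m-1)$-jets at $x$ of the waves $Qh$, $h\in C_c^\infty(U)$, are arbitrary. If $\xi$ is incoming and $a\in\ker p(\xi)$, some such wave has value $0$ and differential $a\otimes\xi$ at $x$.*

*Proof.* Test a linear relation among the jets on incoming beams. Its part of highest order vanishes on $\ker p(\xi)$ for all incoming $\xi$, so it is zero by Lemma 3.2. For the second claim, the $1$-jets of the waves form a closed subspace, and it contains the limit of the $1$-jets of $\hbar e^{\tau\phi}b$. For real $a$, take real parts. ∎

## 4. Higher order linearization

Let $x\in\mathbb D$, let $\xi_0$ be outgoing, and let $(\xi_1,\dots,\xi_k)$ be a real collision at $\xi_0$ with each $\xi_j$ incoming up to sign. Let $h_j$ generate beams $e^{\tau\phi_j}\alpha_j$ for $L$, and let $h_0$ generate a beam $e^{\tau\phi_0}b$ for $L^*$, with $d\phi_j(x)=\xi_j$. The total phase has the form
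$$\phi_0+\dots+\phi_k=\tfrac12\mathsf Hy\cdot y+\varphi(y),\qquad\varphi=O(|y|^3),\quad\operatorname{Im}\mathsf H>0.$$
For a formal series $\beta$ in $(y,\hbar)$, put
$$\mathbb E_0\beta=\exp\big(-\tfrac\hbar2\mathsf H^{-1}\partial\cdot\partial\big)\beta\,\big|_{y=0},\qquad\mathbb E\beta=\mathbb E_0(e^{\varphi/\hbar}\beta).$$
The map $\mathbb E_0$ preserves weight, and $\mathbb E-\mathbb E_0$ raises it.

**Proposition 4.1.** *If the sources have sufficiently small supports, then*
$$\mathcal I\sim c\,\lambda^{-(n+1)/2}\,\tau^{e_k+m}\,\mathbb E\langle b,\alpha\rangle,\tag{4.1}$$
*where $c\ne0$ depends only on $\mathsf H$. The coefficients of the series $\alpha$ are polynomials in the numbers $q(\xi_J)^{-1}$ and in the Taylor coefficients of $\phi_j,\alpha_j$, $j\geq1$. If $\alpha_j=\varrho_ja_j$ modulo higher weight, then $\alpha=\varrho_1\cdots\varrho_k\mathcal A$ modulo higher weight.*

*Proof.* The inequalities in Definition 1.1 imply that the $k+1$ directions are distinct. Let $x^+\in U$ be the end of the outgoing segment. Since this segment is direct, no incoming ray has a point after $x$ that lies in $J^-(x^+)$. By Lemma 3.1, the incoming segments meet only at $x$.

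Thus, for a small neighborhood $K$ of $x^+$, the incoming half rays meet inside $I^-(K)$ only at $x$. We take $\operatorname{supp}h_0\subset K$.

Put $\phi_J=\sum_{j\in J}\phi_j$. For $2\le|J|\le k-1$, the matrix $p(\cdot,d\phi_J)$ has inverse $\tilde p/q$ near $x$, and $\operatorname{Im}\phi_J$ is comparable to $|y|^2$. By induction on $|J|$, we can solve (2.2) algebraically in powers of $\hbar$ and cut off near $x$. Section 2 then gives
$$w_J=\tau^{e_{|J|}}e^{\tau\phi_J}\alpha_J+\text{negligible}\qquad\text{on }I^-(K).$$
The sum in (2.3) is therefore $\tau^{e_k+m}e^{\tau(\phi_1+\dots+\phi_k)}\alpha$ up to a negligible error. Stationary phase [Hö, Theorem 7.7.5] gives (4.1).

For the last claim, $\hbar\partial$ acts on the amplitude of $e^{\tau\phi_J}\alpha_J$ as $\xi_J$ plus terms that raise weight. Partitions that do not attain the maximum carry an extra factor $\hbar$. So the recursion at lowest weight is (1.2). ∎

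**Lemma 4.2.** *Under the assumptions of Theorem 1.1, if $\nu\in\mathrm{In}_1(x)$ and $\nu'\in\mathrm{Out}_1(x)$, then $\gamma_2^+(\nu)$ meets $\gamma_2^-(\nu')$. The same holds with the systems exchanged.*

*Proof.* Choose a three dimensional subspace that contains the two covectors at $x$ and meets $\Gamma_x$. Perturb $(f,x)$ to a regular pair and the subspace to a good one.

By (c), for suitable constant vectors $c_j$, the function $\langle\tilde p^*(\xi_0)c_0,\mathcal A\rangle$ is a nonzero rational function of $(\xi_0,\theta)\in X^4$. Here the collision is given by (3.1) and $a_j=\tilde p(\theta_j)c_j$. We can therefore make this function nonzero at a real collision with $\xi_0$ close to the outgoing covector and all three $\theta_j$ close to the incoming one. By Propositions 4.1 and 2.1, $\mathcal I$ is not negligible in either system.

For $k=3$, every term of (2.3) contains $v$ and at least one first order wave $w_j$, and all other factors are tempered. In the second system, the outgoing half ray must therefore meet one of the three incoming half rays. The meeting points stay in a compact $\hat g$-diamond. Letting the perturbations tend to zero proves the lemma. ∎

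This argument needs no information about resonances or slow waves in the second system.

## 5. Broken rays and the diffeomorphism

**Proposition 5.1.** *There is a diffeomorphism $\Phi_f:\mathbb D^{(1)}_f\to\mathbb D^{(2)}_f$ that preserves the cones and is the identity on $U$. It depends only on the two cone fields, it is smooth in $f$, and $\Phi_f^*q_2$ is a nonvanishing multiple of $q_1$.*

*Proof.* For $x\in\mathbb D^{(1)}$ and $y\in\mathbb D^{(2)}$, write $x\sim y$ if, for both signs,
$$\partial J_1^\pm(x)\cap U\subset J_2^\pm(y),\qquad\partial J_2^\pm(y)\cap U\subset J_1^\pm(x).$$
Call $x$ and $y$ *linked* if there are $\nu\in\mathrm{In}_1(x)\cap\mathrm{In}_2(y)$ and $\nu'\in\mathrm{Out}_1(x)\cap\mathrm{Out}_2(y)$ whose rays have different directions at $x$ and also at $y$.

*Step 1: if $x\sim y$, then $x$ and $y$ are linked.* Put $Z_1=J_1^+(x)\cap U$ and $Z_2=J_2^+(y)\cap U$. A point of $\partial J_1^-(x)\cap U$ other than $x,y$ lies in neither set. Hence $Z_1\cup Z_2$ has a boundary point $z$ in $U$.

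Take a small box in $U$ around $z$, foliated by timelike segments from $I^-(z)$ to $I^+(z)$. Their lower ends lie outside $Z_1\cup Z_2$, and their upper ends lie inside it. The first point of $Z_1$ on such a segment belongs to $Z_2$, and conversely. Thus $Z_1=Z_2$ in the box.

Let $z'\neq x,y$ lie on the common boundary. By (C2), it is the end of a ray segment from $x$, whose last piece $[z'',z']$ lies in $\partial J_2^+(y)$. A causal curve from $y$ to $z''$ followed by this piece is again a ray segment. So the direction at $z''$ belongs to $\mathrm{Out}_1(x)\cap\mathrm{Out}_2(y)$.

Reversing time gives a common incoming direction $\nu$. The common boundary meets an $n$-parameter family of segments, and $n\ge2$. We can therefore choose $z'$ off both curves $\gamma_i^+(\nu)$, which makes the directions different.

*Step 2: if $x_0,y_0$ are linked, there is a local diffeomorphism $\Phi$ with $\Phi(x_0)=y_0$ and $x\sim\Phi(x)$.* By directness, the two linking half rays meet only at $x_0$ in the first system and only at $y_0$ in the second. By compactness and (C3), nearby pairs of half rays meet at most once, near these points, and by direct segments. By Lemma 4.2, such a pair meets in one system exactly when it meets in the other.

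Parametrize these pairs by their meeting point $x$ in the first system and their directions $\theta,\theta'$ there. The meeting point $y(x,\theta,\theta')$ in the second system is smooth by the implicit function theorem.

Fix $x,\theta$ and vary $\theta'$. The canonical form $\xi\cdot dx$ vanishes on the family of bicharacteristics issuing from $x$. The Hamilton flow preserves this property, so it holds over $U$ and then along the corresponding family in the second system. Thus the outgoing covector at $y$ annihilates $\partial_{\theta'}y$. But $\partial_{\theta'}y$ is tangent to the fixed incoming ray, on which this covector does not vanish. Hence $\partial_{\theta'}y=0$.

In the same way $\partial_\theta y=0$, so $y=\Phi(x)$. Exchanging the systems gives a smooth inverse.

Now let $\nu\in\mathrm{In}_1(x)$ be arbitrary. By Lemma 4.2, $\gamma_2^+(\nu)$ meets each of the outgoing half rays through $y=\Phi(x)$ just considered. By Lemma 3.1, it meets at most one of them after $y$. So it meets another at or before $y$, and its base point lies in $J_2^-(y)$. By density, $\partial J_1^-(x)\cap U\subset J_2^-(y)$. The other three inclusions follow by symmetry.

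*Step 3: if $x\sim y$ and $x\sim\tilde y$, then $y=\tilde y$.* By Steps 1 and 2, choose three $\nu_i\in\mathrm{In}_1(x)\cap\mathrm{In}_2(y)$ with different directions at $y$. Choose also three $\nu'_j\in\mathrm{Out}_1(x)\cap\mathrm{Out}_2(\tilde y)$ with different directions at $\tilde y$. Lemma 4.2 gives points $r_{ij}\in\gamma_2^+(\nu_i)\cap\gamma_2^-(\nu_j')$.

By Lemma 3.1, at most three of these nine points come after $\tilde y$, and at most three come before $y$. Hence $y\le r_{ij}\le\tilde y$ for some $i,j$. By symmetry $\tilde y\le y$.

*Step 4: conclusion.* Suppose that $x_l\sim y_l$ and $x_l\to x\in\mathbb D^{(1)}$. Each point of $\partial J_1^\pm(x)\cap U$ is a limit of points of $\partial J_1^\pm(x_l)\cap U$, as one sees on a short timelike curve through it. It follows that the $y_l$ stay in a compact subset of $\mathbb D^{(2)}$. The same observation and (C1) show that every limit point $y$ satisfies $x\sim y$.

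Each $x\in U$ is linked to itself by short segments, so $x\sim x$. Thus the domain of $\sim$ is nonempty, open and closed in the connected set $\mathbb D^{(1)}$. The same holds for its range. By Steps 2 and 3, $\sim$ is the graph of a diffeomorphism $\Phi$.

In Step 2, $\Phi$ maps an open family of rays to rays. By duality, $\Phi^*q_2$ vanishes on an open piece of $\partial\Gamma^{(1)}_x$, so it is proportional to $q_1$. Since $\partial\Gamma_x$ is a connected component of the punctured real zero set, $\Phi^*\Gamma^{(2)}=\pm\Gamma^{(1)}$. The sign is positive on $U$, hence everywhere.

Finally, $\Phi_f(x)$ is locally the unique meeting point of two nontangent rays that depend smoothly on $(f,x)$. It is therefore smooth in $(f,x)$. ∎

## 6. Continuation of collisions to complex covectors

We identify the diamonds by $\Phi_f$ and rescale $q_2,\tilde p_2$ so that $q_1=q_2=q$. Matched beams now have the same phase. We write matched outgoing beams as
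$$v^{(i)}=e^{\tau\phi_0}b^{(i)},\qquad b^{(i)}\sim\sum\hbar^rb_r^{(i)}.$$

Let $\Pi\subset T_x^*M$ be good for the first system and contain an incoming covector. Take finitely many outgoing segments at $x$ with covectors in $\Pi$. Let $\Omega$ be the disjoint union of small neighborhoods of these covectors in $\Pi\cap\partial\Gamma_x$. Each $\xi\in\Omega$ then carries a nearby outgoing segment, chosen smoothly. The next proposition is the central step.

**Proposition 6.1.** *Fix $\zeta\in X$ and a constant vector $c$. For $\xi\in\Omega$ there are matched outgoing beams with $d\phi_0(x)=\xi$ and $b_0^{(2)}(x)=\tilde p_2^*(\xi)c$ that have the following property. Every Taylor coefficient of $b^{(1)}$ and $b^{(2)}$ at $x$ agrees almost everywhere on $\Omega$ with a rational function on $X$ that is regular at $\zeta$.*

*Proof.* Let $\mathcal O$ be the ring of rational functions on $X$ regular at $\zeta$. Let $\mathcal G$ be the space of functions on $\Omega$ modulo equality almost everywhere. It is an $\mathcal O$-module containing $\mathcal O$.

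Choose coordinates with $dy^0\in\Gamma_x$ and $dy^0(\partial_\xi q(\zeta))\ne0$. Define $v^{(2)}$ by (3.3) with $\varrho=1$ and $\mu=1$, and let $v^{(1)}$ be the matched beam. The Taylor coefficients of $\phi_0$ and $b^{(2)}$ lie in $\mathcal O$.

Let $\bar b$ be the Taylor series of $b^{(1)}$ with its coefficients reduced to $\mathcal G/\mathcal O$. We must show that $\bar b=0$. Suppose not, and let $\beta$ be its nonzero part of lowest weight. The equation $L_1^*v^{(1)}=0$ is $\mathcal O$-linear in the Taylor coefficients of $b^{(1)}$. At lowest weight it gives
$$p_1^*(\xi)\beta=0.\tag{6.1}$$

*Choice of incoming waves.* In the oval $\mathbb P(\Pi\cap\partial\Gamma_x)$, choose a closed arc of incoming directions that is disjoint from the directions of $\overline\Omega$. Take $\theta_1,\dots,\theta_k$ with distinct directions in this arc.

If $\theta_4,\dots,\theta_k$ are replaced by zero in (3.1), each of $\kappa_1,\kappa_2,\kappa_3$ vanishes on the oval only at two points of the arc. It therefore has constant sign on $\overline\Omega$. This remains true when $\theta_4,\dots,\theta_k$ are small. After changing the signs of some $\theta_j$, we obtain a nonempty open set $\Theta$ of real points of $X^k$ for which all $\kappa_j$ are positive on $\Omega$.

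Fix $\theta\in\Theta$ that gives a collision at $\zeta$, and fix $a_j\in\ker p_1(\theta_j)$. Then $\theta$ gives a collision at almost every $\xi\in\Omega$. Its amplitude $\mathcal A(\xi)$ has entries in $\mathcal O$.

In the first system, use (3.3) to construct beams with covectors $\theta_j$, parameters $\mu_j$, and amplitudes $\varrho_ja_j$ modulo higher weight. Take $\varrho_j=1$ for $j\ge3$. Match these beams in the second system, and replace their large parameter $\lambda$ by $\kappa_j(\xi)\lambda$. The incoming beams depend on $\xi$ only through the $\kappa_j$, which are units of $\mathcal O$. So their Taylor coefficients lie in $\mathcal O$ *in both systems*.

At $\zeta$, the Hessian $\mathsf H$ depends on $\mu_1,\mu_2$ through $i\kappa_1\mu_1\mathsf Q_1+i\kappa_2\mu_2\mathsf Q_2$. Since $\mathsf Q_1+\mathsf Q_2>0$, its determinant is a nonzero polynomial in $(\mu_1,\mu_2)$. Choose $\mu_1,\mu_2>0$ with $\det\mathsf H(\zeta)\ne0$. Then $\mathbb E$ also has coefficients in $\mathcal O$.

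*Comparison.* Apply (4.1) to both systems for almost every $\xi\in\Omega$. The integrals and the constants $c$ agree. All coefficients of $\mathbb E\langle b^{(2)},\alpha^{(2)}\rangle$ lie in $\mathcal O$, so the same is true of $\mathbb E\langle b^{(1)},\alpha^{(1)}\rangle$. In other words, $\mathbb E\langle\bar b,\alpha^{(1)}\rangle=0$. At lowest weight this says
$$\mathbb E_0\big(\varrho_1\varrho_2\langle\beta,\mathcal A\rangle\big)=0.$$
The linear forms annihilating $\dot\gamma_1(x)$ and those annihilating $\dot\gamma_2(x)$ together span all linear forms. Hence the products $\varrho_1\varrho_2$ span all polynomials. So $\psi=\langle\beta,\mathcal A\rangle$ satisfies $\mathbb E_0(\varrho\psi)=0$ for every polynomial $\varrho$.

The Gaussian identity
$$\hbar\,\mathbb E_0\partial_j(\varrho\psi)=-\mathbb E_0\big((\mathsf Hy)_j\varrho\psi\big)$$
shows that $\partial_j\psi$ has the same property. If $\psi\ne0$, some derivative of it is nonzero and independent of $y$, which is impossible. Therefore
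$$\langle\beta,\mathcal A(\xi)\rangle=0.\tag{6.2}$$

With $a_j=\tilde p_1(\theta_j)c_j$, the vector $\mathcal A(\zeta)$ is rational in $\theta$. By Lemma 3.4, the $\theta$ we have used are Zariski dense in $X^k$. As $k$ and the polarizations vary, their amplitudes thus have the same span as the amplitudes of all collisions at $\zeta$.

By (b), finitely many such vectors $\mathcal A(\xi)$ and columns of $p_1(\xi)$ form a matrix that is invertible at $\zeta$, hence invertible over $\mathcal O$. Equations (6.1) and (6.2) give $\beta=0$, a contradiction. ∎

In (3.2), the term that contains $\phi''$ is scalar and is the same for both systems. Hence, for an outgoing segment $\sigma$ with covector $\xi$ at $x$,
$$b_0^{(1)}(x)=H_0(\sigma)\,b_0^{(2)}(x).$$
The map $H_0(\sigma):\ker p_2^*(\xi)\to\ker p_1^*(\xi)$ is an isomorphism. It is smooth in $(f,\sigma)$ and does not depend on the beam.

**Lemma 6.2.** *There is a smooth bundle isomorphism $H$, smooth in $f$ and equal to the identity over $U$, such that $H(x)$ restricts to $H_0(\sigma)$ for every outgoing segment $\sigma$ at $x$.*

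*Proof.* First let $(f,x)$ be regular, and put $h(\xi)=H_0(\sigma(\xi))\tilde p_2^*(\xi)$. By Proposition 6.1, $h|_\Omega$ extends to a rational function on $X$ with no poles. By Lemma 3.3, $h=H_\Pi\tilde p_2^*$ on $\Omega$. By Lemma 3.2, $H_\Pi$ is determined by any one component of $\Omega$. So the same matrix works for all outgoing segments with covector in $\Pi$.

We claim that $H_\Pi$ is locally independent of $\Pi$. Finitely many of the kernels span the fiber. Moving their covectors smoothly with $\Pi$ extends $H_\Pi$ smoothly to all nearby subspaces. By density, the identity $h=H_\Pi\tilde p_2^*$ holds on these subspaces as well.

Let $\Pi$ be good, $\eta\notin\Pi$ and $\ell\in\Pi^*$. Put $\Pi_s=\{\xi+s\ell(\xi)\eta:\xi\in\Pi\}$ and $\dot H_\ell=\partial_sH_{\Pi_s}|_{s=0}$. The function $h-H_\Pi\tilde p_2^*$ vanishes on $\Pi\cap\partial\Gamma_x$. Let $g(\xi)$ be its derivative along a tangent vector to $\partial\Gamma_x$ that lies in $\eta+\Pi$. Differentiating the identity on $\Pi_s$ gives
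$$\ell(\xi)g(\xi)=\dot H_\ell\,\tilde p_2^*(\xi).$$
Since $\ell$ is arbitrary, $g$ extends to $X$ without poles. It has degree $D-m-1$ and satisfies $gp_2^*=0$. By Lemma 3.3, $g=0$, and so $\dot H_\ell=0$. These variations span the tangent space of the Grassmannian, and good subspaces are dense. This proves the claim.

Thus one matrix $H$ works on an open set of outgoing directions. Given any other outgoing segment, choose good subspaces that meet this open set, contain an incoming covector, and contain covectors tending to that of the given segment. They all have $H_\Pi=H$. By continuity, $H$ works for the given segment.

Near an arbitrary pair $(f,x)$, choose finitely many smoothly varying outgoing segments whose kernels span. They give a smooth formula for $H$ that is correct at regular pairs. By (H4), it restricts to every $H_0(\sigma)$ at all pairs. The map $H$ is onto because the kernels of $p_1^*$ span. Short segments in $U$ show that $H=\mathrm{Id}$ there. ∎

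The polynomial $p_1^*H$ vanishes on $\ker p_2^*$ for outgoing covectors. Lemma 3.2 gives $p_1^*H=Kp_2^*$, where $K$ is a smooth bundle isomorphism equal to the identity over $U$. Put $A=K^t$ and $B=H^t$.

**Proposition 6.3.** $L_2A=BL_1$ *on* $\mathbb D$.

*Proof.* Identify the bundles by $A$ and $B$. Then $p_1=p_2$, and matched outgoing beams have the same leading amplitude on their ray. Put
$$\delta=v^{(1)}-v^{(2)}=e^{\tau\phi_0}\sum\hbar^r\delta_r.$$
We construct differential operators $V_r$ of order at most $D-1-r$, smooth in $f$, such that all matched outgoing beams satisfy
$$\tilde P^*L_1^*\delta=V_rv^{(2)}.\tag{6.3}$$
Here $\tilde P^*$ has principal symbol $\tilde p^*$. Start with $V_0=\tilde P^*(L_2^*-L_1^*)$.

Suppose $V_r$ is given, with principal symbol $\mathsf v_r$. The difference $\delta$ vanishes near the endpoint in $U$. The transport equations therefore give $\delta_j=0$ to infinite order for $j<r$, and
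$$\mathcal T\delta_r=\mathsf v_rb_0\quad\text{on the ray}.\tag{6.4}$$

We claim that $\delta_r=0$ on the ray. For $r=0$ this is our normalization. For $r\ge1$, we have $\mathcal Tb_0=0$, so variation of constants in (6.4) gives
$$\delta_r(x)=H_r(\sigma,\xi)b_0(x).$$
The scalar factor involving $\phi_0''$ cancels. Thus $H_r$ is independent of the beam, smooth, and homogeneous of degree $-r$ in $\xi$.

At a regular pair, Proposition 6.1 shows that $H_r\tilde p^*$ extends from $\Omega$ to $X$ without poles. It vanishes by Lemma 3.3. By density of good subspaces and regular pairs, it vanishes for every outgoing segment. Every point of an outgoing segment before its end is the start of another one, so the claim follows.

Now (6.4) shows that $\mathsf v_r$ vanishes on $\ker p^*(\xi)$ for outgoing $\xi$. By Lemma 3.2, $\mathsf v_r=\mathsf v'p^*$. Choose $V'$ with principal symbol $\mathsf v'$ and set $V_{r+1}=V_r-V'L_2^*$. This completes the induction.

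We reach $V_D=0$, so $\delta=0$ to all orders. Hence $L_1^*-L_2^*$ annihilates every outgoing beam. Its order is less than $m$, so its symbol of highest order vanishes by Lemma 3.2. Thus $L_1^*=L_2^*$. ∎

## 7. Proof of main theorem

*Proof of Theorem 1.1.* Part (i) is Propositions 5.1 and 6.3.

Write $w_h^{(i)}=\partial_hu_f^{(i)}=Q_ih$. Formula (2.1) gives uniqueness within the causally convex diamond, so
$$w_h^{(2)}(\Phi_f(x))=A_f(x)\,w_h^{(1)}(x).\tag{7.1}$$
Differentiate this in a second source direction and antisymmetrize. In local trivializations,
$$dw^{(2)}_{h'}(\partial_h\Phi)-dw_h^{(2)}(\partial_{h'}\Phi)=(\partial_hA)w_{h'}^{(1)}-(\partial_{h'}A)w_h^{(1)}.\tag{7.2}$$

*Part (ii).* Fix $(f,x)$, and let $Z$ be the space of $h$ with $w_h^{(1)}(x)=0$. For $h,h'\in Z$, the right side of (7.2) vanishes at $x$. By Lemma 3.5, we can choose $h,h'\in Z$ with $dw_h^{(2)}=a\otimes\xi$ and $dw_{h'}^{(2)}=a'\otimes\xi'$, for any incoming covectors and nonzero polarizations. Then
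$$\xi'(\partial_h\Phi)\,a'=\xi(\partial_{h'}\Phi)\,a.$$
The rank is at least two, so Lemma 3.2 lets us choose $a'$ independent of $a$ for a dense set of incoming $\xi'$. These covectors span the cotangent space. Hence $\partial_h\Phi=0$ for the special sources $h$. Using these $h$ in (7.2) gives $\partial_{h'}\Phi(x)=0$ for every $h'\in Z$.

By Lemma 3.5, $(f,x)\mapsto u_f^{(1)}(x)$ is a submersion into $E_1$ on sufficiently large families of sources. By (7.1) and the preceding paragraph, the kernel of its differential is killed by the differential of $(f,x)\mapsto u_f^{(2)}(\Phi_f(x))$. So the second map factors locally through the first by a smooth map $\Psi$. Enlarging the family does not change the germ of $\Psi$. Exchanging the systems gives its inverse.

*Part (iii).* The cones do not depend on $f$, so neither does $\Phi$. If $m\ge2$, the term $\partial_zF_i$ does not enter (3.2). Hence $H$, $A$ and $B$ are independent of $f$.

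Let $m=1$. Equation (7.2) becomes $(\partial_hA)w^{(1)}_{h'}=(\partial_{h'}A)w^{(1)}_h$. Each $A_f$ maps $\ker p_1(\xi)$ into $\ker p_2(\xi)$, and so does $\partial_hA$.

Suppose $w_h^{(1)}(x)\in\ker p_1(\xi)$ and $w_{h'}^{(1)}(x)\in\ker p_1(\xi')$, where $\xi,\xi'\in\partial\Gamma_x$ are not parallel. Then both sides lie in
$$\ker p_2(\xi)\cap\ker p_2(\xi')\subset\ker p_2(\xi+\xi')=\{0\},$$
because $\xi+\xi'\in\Gamma_x$. Varying $h'$ gives $\partial_hA(x)=0$. By Lemmas 3.2 and 3.5, such $h$ span all sources. So $A$ is independent of $f$, and hence so is $B=p_2Ap_1^{-1}$.

For any $m$, integrating (7.1) from $0$ to $f$ now gives $u_f^{(2)}=Au_f^{(1)}$. By (i), $P_2A-BP_1$ has order zero. Thus $N_2(Au)-BN_1(u)$ is a pointwise function of $u$. At $u=u_f^{(1)}$ it equals $f-Bf=0$. The attained set is open by Lemma 3.5. ∎

## 8. The Dirac equation and elasticity

### 8.1. Proof of Theorem 1.2

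Conditions (H1) and (H2) hold with $q=g^{-1}(\xi,\xi)$. The operator $L\tilde P$ is normally hyperbolic, so it has a retarded Green operator [BGP]. Composing this with $\tilde P$ gives $Q$, and $Q^*$ is obtained in the same way.

Applying $\tilde P$ to the equation gives a semilinear wave system. It has the same retarded solutions, because $P\tilde P$ is injective on retarded sections. The usual small data theory [Rau, Chapter 6] gives $u_f$ on $I^-(U)$, which we take as $M$. This proves (H3).

For (H4), take $d_l=0$. Then
$$\mathcal A=-\partial_z^kF(x,u_f(x))(a_1,\dots,a_k).$$
Let $R(x,z)\subset E_x'$ be the span of the values of all $\partial_z^kF(x,z)$, $k\ge3$. Suppose that $R=E_x'$ and $\partial_z^3F\ne0$ at $u_f(x)$. By Lemmas 3.2 and 3.4, the amplitudes of $k$-collisions at any $\zeta$ span all values of $\partial_z^kF$. Every subspace on which $g^{-1}$ is nondegenerate therefore satisfies (a) and (b). It also satisfies (c), since the kernels of $p^*$ span.

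The set of such $(x,z)$ is open, and we show that it is dense. By (N), $\partial_z^3F$ cannot vanish on an open set. Suppose $R\ne E'_x$ on an open set, and shrink to where $\dim R$ is maximal. There $R$ is a smooth subbundle that is stable under $\partial_z$, so it is locally independent of $z$. A smooth nonzero $\ell(x)$ annihilating it contradicts (N).

The map $(f,x)\mapsto u_f(x)$ is open by Lemma 3.5, so (H4) follows. Theorem 1.1 applies, and a diffeomorphism preserving Lorentzian cones is conformal. ∎

### 8.2. Generic elastic media

Write a covector as $\xi=(\omega,\eta)$. At displacement gradient $G$, the symbol of (1.3) is
$$p=\rho\,\big(\omega^2-\mathsf C(x,G;\eta)\big),\qquad\rho\,\mathsf Ca\cdot a=\partial_G^2W(a\otimes\eta,a\otimes\eta).$$
We take $q=\det p$, $\tilde p=\operatorname{adj}p$ and $d_l=l+1$.

**Lemma 8.1.** *For a residual set of media, (E) implies (H1)–(H4). It also implies that, for a dense set of $x$, the derivative of $G\mapsto\mathsf C(x,G;\cdot)$ at $G=0$ is injective.*

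*Proof.* The largest eigenvalue of $\mathsf C$ is simple and is a maximum of positive definite quadratic forms in $\eta$. Its Hessian is therefore positive definite. This gives (H1) and (H2) at $G=0$, and both persist under small perturbations on compact sets.

Adding a small positive multiple of the null Lagrangian $(\operatorname{tr}G)^2-\operatorname{tr}G^2$ makes $W$ strictly convex near $G=0$ without changing the equation. The equation is then symmetric hyperbolic in $(\partial_tu,\nabla u)$. Small data existence and sharp finite speed of propagation [Rau, JMR] give (H3).

Fix $x$, a matrix $G$ with $\det(I+G)>0$ and $\mathcal E\ne0$, and a subspace $\Pi$. Put
$$s(a,\eta)=\operatorname{sym}\big((I+G)^ta\otimes\eta\big).$$
For complex $\eta\ne0$, this is injective in $a$. Primes below denote derivatives in $\mathcal E$. The Hessian $\mathcal W''$ enters $pa\cdot a$ through $-\mathcal W''(s,s)$. So varying $\mathcal W''$ varies $p(\xi)$ through all complex symmetric matrices.

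By generic transversality, for $\mathcal W''$ outside a proper algebraic set, $p$ is transversal to the rank strata on $(\Pi\otimes\mathbb C)\setminus0$. Symmetric matrices of corank at least two have codimension three. Their preimage is conic and discrete, hence empty. This proves (a), and the kernels of $p$ on $X$ are one dimensional.

Let $\zeta\in X$ and $0\neq a_0\in\ker p(\zeta)$. For a $3$-collision at $\zeta$, put $s_j=s(a_j,\eta_j)$, where $\eta_0$ is the spatial part of $\zeta$. Then
$$a_0\cdot\mathcal A=\mathcal W''''(s_0,s_1,s_2,s_3)+\text{terms independent of }\mathcal W''''.$$
The class $[s_1]$ determines $[\eta_1]$ up to two choices. By Lemma 3.4, it takes infinitely many values as the collision varies. By unique factorization, two collisions have nonproportional symmetric products $s_0s_1s_2s_3$.

The tensors $\mathcal W''''$ for which all these amplitudes vanish at $\zeta$ thus have complex codimension at least two. As $[\zeta]$ runs over a curve, their union lies in a proper algebraic set. Outside this set, (b) and (c) hold using only $3$-collisions.

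The exceptional values of $\rho$ and the $4$-jet of $\mathcal W$ form a semialgebraic null set, so they are nowhere dense. Let $(x,G)$ and $\Pi$ range over countable dense sets. For a residual set of media, we obtain regularity at a dense set of $(x,G)$. By Lemma 3.5, the map $(f,t,x)\mapsto(x,\nabla u_f)$ is open on the diamond. This gives (H4).

It remains to consider the derivative of $\mathsf C$ at $0$ in a direction $G$. The third derivative of $\mathcal W$ enters it through $\mathcal W'''(\operatorname{sym}G,s,s)$. A quadratic form that vanishes on every $s=\operatorname{sym}(a\otimes\eta)$ is zero, because these matrices are Zariski dense in the irreducible cubic $\det s=0$.

If $\operatorname{sym}G\ne0$, the vanishing of this derivative therefore imposes 21 independent conditions on $\mathcal W'''$. Since $G$ has only nine parameters, a generic $\mathcal W'''$ admits no such $G$. We impose this at a countable dense set of $x$.

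If $G$ is antisymmetric, rotation invariance of $W$ shows that the derivative is $[G,\mathsf C]$. If this vanished for some $G\ne0$, the axis of $G$ would be an eigenvector of $\mathsf C$ for every $\eta$. Then $q$ would be reducible. ∎

### 8.3. Proof of Theorem 1.3

The linearizations agree over $U$ by the proof of Proposition 2.1. So do the cones $\Gamma$, which contain $dt$. Thus Theorem 1.1 applies, and it remains to remove the gauge.

*Step 1: $\Phi_f$ preserves the splitting into time and space.* In each medium, the involution $(\omega,\eta)\mapsto(\omega,-\eta)$ preserves $q$ and $\Gamma$. Transport the two involutions to one cotangent space by $\Phi_f$, and call them $R_1,R_2$. The $(-1)$-eigenspace of $R_i$ is the kernel of $d_\xi q$ on its fixed line. So $R_1=R_2$ if their fixed lines agree.

Otherwise these lines span an invariant plane. It meets $\Gamma$ in a sector whose edges $\xi_\pm$ are exchanged by each $R_i$. Hence $R=R_1R_2$ satisfies $R\xi_\pm=e^{\pm s}\xi_\pm$, with $s>0$ after relabeling. Since $R-I$ has range in this plane, $R$ is the identity on a complementary plane $Y$.

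The tangent hyperplane to $\partial\Gamma$ at $\xi_+$ is $R$-invariant and does not contain $\xi_-$, so it is $\mathbb R\xi_+\oplus Y$. Near $\xi_+$, the cone $\partial\Gamma$ is therefore generated by $\xi_++\varphi(y)\xi_-+y$, $y\in Y$, with $\varphi$ smooth and
$$\varphi(e^{-s}y)=e^{-2s}\varphi(y).$$
Iteration shows that $\varphi$ is a quadratic form. An open piece of $\partial\Gamma$ then lies in a quadric, which contradicts irreducibility of the sextic $q$.

Thus $R_1=R_2$, and locally $\Phi_f(t,x)=(t_f'(t),x_f'(x))$.

*Step 2: the change of variables is linear in $u$.* Let $O_T$ be the connected set of points whose travel time to $O$ is less than $T/2$. Then $\{T/2\}\times O_T\subset\mathbb D_0^{(1)}$. Fix a point of $O_T$ and work near it, with $(f,t)$ near $(0,T/2)$. Following a path from $O$ gives $t'_f(t)=t$. So the map of Theorem 1.1(ii) has the form
$$\Psi(t,x,u)=(t,\psi(t,x,u),z(t,x,u)).$$
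By Lemma 3.5, the $1$-jet of $u_f$ takes all values near zero. Since $\psi(t,x,u_f)$ does not depend on $t$, we get $\psi=\psi(x)$. Then (7.1) gives $A_f=\partial_uz(t,x,u_f)$.

The coefficient of $\partial_t$ in $L_2A_f=B_fL_1$ gives $\partial_tA_f=0$. Hence $\partial_uz$ is independent of $t$ and $u$, and $z=A(x)u$.

*Step 3: the gauge is trivial.* Comparing principal symbols gives $B=(\rho_2\circ\psi/\rho_1)A$ and
$$\mathsf C_2\big(\psi(x),(AG+(\nabla A)u)D\psi^{-1};D\psi^{-t}\eta\big)=A\,\mathsf C_1(x,G;\eta)A^{-1}\tag{8.1}$$
for $(u,G)$ near zero. Differentiate in $u$. The injectivity in Lemma 8.1 gives $\nabla A=0$ on a dense set. Hence $A=I$ on $O_T$.

Next differentiate (8.1) in an antisymmetric direction $G$. The right side gives $[G,\mathsf C_1]$, which by (8.1) is also the derivative of $\mathsf C_2$ in the direction $G$. Injectivity gives $GD\psi^{-1}=G$ for every antisymmetric $G$. Thus $D\psi=I$ and $\psi=\mathrm{id}$.

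We now have $L_2=\beta L_1$ with $\beta=\rho_2/\rho_1$. Both operators are formally symmetric, so $[L_1,\beta]=0$. The principal symbol of this commutator, evaluated at $\eta=\nabla\beta$, shows that $\nabla\beta=0$. Hence $\rho_1=\rho_2$ on $O_T$.

Finally, (8.1) says that $W_1-W_2$ is affine along rank-one lines near $G=0$. Such a function is a linear combination of $1$ and the minors of $I+G$ [Ba]. Rotation invariance leaves only $1$ and $\det(I+G)$. Both coefficients vanish because $W_1-W_2=O(|G|^2)$. Therefore $\mathcal W_1=\mathcal W_2$ near $\mathcal E=0$. ∎
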